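\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{{\bf Z}}
\def\CC{{\bf C}}
\def\QQ{{\bf Q}}
\def\PP{{\bf P}}

\newtheorem{prop}{\rm PROPOSITION}[section]
\newtheorem{dfn}[prop]{\rm DEFINITION}
\newtheorem{rem}[prop]{\rm REMARK}
\newtheorem{lem}[prop]{\rm LEMMA}

\title{RATIONAL FIBRATIONS OF LOCALLY SYMMETRIC VARIETIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the quotient of a bounded symmetric domain by an irreducible lattice has no rational fibration over a variety of general type, unless the domain is a ball or a Lie ball. The second exception is necessary: we construct such a fibration on an arithmetic quotient of the Lie ball of dimension five.
\end{abstract}

\section{Introduction}

Let $D$ be a bounded symmetric domain of dimension $n$, let $G$ be the identity component of its automorphism group, and let $\Gamma\subset G$ be an irreducible lattice. The quotient $X=\Gamma\backslash D$ is a quasi-projective variety. Siegel and Hilbert modular varieties are the classical examples. Two series of domains will play a special role. These are the {\em balls}, attached to ${\rm SU}(n,1)$, and the {\em Lie balls}, attached to ${\rm SO}(2,n)$ with $n\geq 3$.

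By a {\em rational fibration} we mean a dominant rational map $f:X\dashrightarrow Y$ to a smooth projective variety with $0<\dim Y<n$. Every variety of dimension at least two has rational fibrations over projective spaces. Our question is whether the base can be of general type.

For balls it can. Livn\'e found ball quotient surfaces that map onto curves of genus at least two, see \cite{Livne} and also \cite{Deraux}. Siu's question about surjections between ball quotients of different dimensions is discussed in \cite{KM}. When $D$ has rank at least two, the theorems of Margulis \cite{Margulis} and Mok \cite{Mok} exclude fibrations over bases with infinite fundamental group or with suitable nonpositive curvature. They do not apply to an arbitrary base of general type, which may be simply connected. There are only finitely many fibrations of general type on a given variety, see \cite{BJR}. To our knowledge it was not known whether any exist in higher rank.

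We prove the following, see Propositions \ref{kappa}, \ref{compact}, \ref{product}, \ref{lie} and \ref{example}.

\medskip
{\bf Fibration Theorem.} {\em Let $f:\Gamma\backslash D\dashrightarrow Y$ be a rational fibration.

(1) If $D$ is neither a ball nor a Lie ball, then $Y$ is not of general type.

(2) If in addition $D$ is not a product of two balls, then $\kappa(Y)\leq 0$. If moreover $\Gamma\backslash D$ is compact, then $Y$ is rationally connected.

(3) If $D$ is a Lie ball and $Y$ is not uniruled, then $\dim Y\geq n/2$.

On the other hand, an arithmetic quotient of the Lie ball of dimension five has a rational fibration over a fourfold of general type. This fourfold is birational to the subvariety of $\PP^8$ given by
$$x_1^2+y_1^2+z_1^2=x_2^2+y_2^2+z_2^2=x_3^2+y_3^2+z_3^2,\qquad x_1y_1z_1=x_2y_2z_2=x_3y_3z_3.$$}

The lattice may have torsion, and there is no assumption on its level. For instance, in a field of Siegel modular functions of degree at least three, every subfield that contains $\CC$ and has smaller transcendence degree has Kodaira dimension at most zero. The example shows that higher rank alone does not imply such a statement.

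Three finer questions are not decided here. We do not know whether $\kappa(Y)=0$ can occur in (2) for a noncompact quotient, whether (2) holds for products of two balls, or which other Lie balls give examples.

The idea is to compare pluricanonical forms on $Y$ with automorphic forms. Outside the exceptional cases, every line bundle on $X$ has a power which is automorphic. If the pullback of $K_Y$ has a moving multiple, Koecher's principle then produces a big line bundle inside a sheaf of logarithmic forms of degree less than $n$. This contradicts a lemma of Bogomolov. The example comes from elliptic K3 surfaces with a movable fibre of type $I_0^*$, and the fibration forgets the position of that fibre.

Section 2 describes line bundles on $X$. It is deduced from known results on cohomology and will not surprise specialists. Section 3 contains the proofs of (1)--(3). In Section 4 we show that the fourfold is of general type, and in Section 5 we map a modular variety onto it. The general facts from birational geometry that we need are gathered in Section 6.

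\section{Line bundles on locally symmetric varieties}

In this section and the next one, $D$ has rank at least two. By \cite{Margulis}, the lattice $\Gamma$ is arithmetic, and each of its normal subgroups is finite or of finite index. A rational fibration can be composed with a finite cover, so we assume that $\Gamma$ is neat.

Write $D=D_1\times\dots\times D_r$ and $G=G_1\times\dots\times G_r$ with $D_i$ irreducible of dimension $n_i$. The projection of $\Gamma$ to every proper subproduct of $G$ is dense. The cotangent bundle of $X$ splits as $\bigoplus\Omega_i$. We put $K_i=\det\Omega_i$ and denote by $\omega_i$ the Chern form of its invariant metric. This form is the pullback of a K\"ahler form on $D_i$.

Let $X^*$ be the Baily--Borel compactification \cite{BB}. Let $\bar X$ be a smooth projective toroidal compactification whose boundary $\Delta$ has simple normal crossings. If $X$ is compact, then $\Delta=0$. We use the following facts about the bundles on $X$ that come from homogeneous bundles on $D$.

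\medskip
(A) (Mumford \cite{Mumford}.) Such a bundle $V$ has a canonical extension $\bar V$ to $\bar X$, compatible with direct sums and tensor operations. The extension of $\Omega^k_X$ is $\Omega^k_{\bar X}(\log\Delta)$, and $K_{\bar X}+\Delta$ is big. In a local frame of $\bar V$, the invariant metric and its inverse grow at most like a power of the logarithm of a local equation of $\Delta$. The invariant volume form has at most Poincar\'e growth.

(B) (Koecher's principle, see \cite[Section 4.2]{Lan}.) Since $X^*-X$ has codimension at least two, every section of $V$ over $X$ extends to a section of $\bar V$.

\begin{dfn}
A domain is {\em nonexceptional} if it is not a ball, a Lie ball or a product of two balls. An {\em automorphic line bundle} is a bundle $\bigotimes K_i^{a_i}$ with $a_i\in\ZZ$.
\end{dfn}

\begin{prop}\label{harmonic}
If $D$ is nonexceptional, then every square integrable harmonic $(1,1)$-form on $X$ is a linear combination of the $\omega_i$.
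\end{prop}

{\em Proof.} The space of these forms is a sum of spaces $H^{1,1}({\mathfrak g},K;\pi)$ over the representations $\pi=\bigotimes\pi_i$ in the discrete spectrum of $L^2(\Gamma\backslash G)$, see \cite{BG}. The trivial representation gives the span of the $\omega_i$. If $\pi$ is nontrivial, then so is every $\pi_i$, because $G_i\Gamma$ is dense in $G$.

A nontrivial irreducible unitary representation of a simple group has no cohomology in degrees below the real rank \cite{BW}. Hence $\pi$ has no cohomology in degree two if the total rank is at least three. The nonexceptional domains of rank two correspond to ${\rm SO}^*(10)$, $E_{6(-14)}$ and ${\rm SU}(2,q)$ with $q\geq 3$. For the first two groups, nontrivial unitary representations have no cohomology below degrees $4$ and $8$ respectively \cite[Section 8]{VZ}.

For ${\rm SU}(2,q)$ we use the classification of \cite{VZ}. A unitary representation with cohomology is determined by real numbers $a_1,a_2,b_1,\dots,b_q$. Its cohomology has types $(R^++l,R^-+l)$ with $l\geq0$, where $R^+$ and $R^-$ count the positive and the negative differences $a_i-b_j$. The case $R^+=R^-=0$ is the trivial representation. If $R^+=R^-=1$, then $q\geq 3$ gives an index $j$ with $a_1=b_j=a_2$. Then $R^+$ and $R^-$ are even, which is a contradiction. \hfill$\Box$

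\begin{prop}\label{picard}
If $D$ is nonexceptional, then every algebraic line bundle $L$ on $X$ has a positive power which is automorphic.
\end{prop}

{\em Proof.} We first note that $X^*-X$ is empty or has codimension at least three. For irreducible $D$ this follows from the list of boundary components. Their codimension is one only for the disc, and is two only for the two-ball and the Lie ball of dimension three. For reducible $D$, a proper rational boundary component is proper in every factor, so codimension two requires a product of two discs.

Therefore $IH^2(X^*,\CC)=H^2(X,\CC)$. By the theorem of Looijenga and Saper--Stern \cite{Looijenga,SS}, intersection cohomology of $X^*$ equals $L^2$-cohomology of $X$. So $c_1(L)$ is represented by a real square integrable harmonic form. By Proposition \ref{harmonic}, this form is $\sum a_i\omega_i+\sigma+\bar\sigma$, where $\sigma$ is a holomorphic $2$-form.

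General complete intersection surfaces in $X^*$ are smooth and miss the boundary. The Hodge decomposition on such a surface $S$ shows that $\sigma|_S=0$. The tangent planes of these surfaces are dense among all tangent planes of $X$, so $\sigma=0$.

Thus $c_1(L)$ lies in the span of the classes $c_1(K_i)$, and hence in their rational span. The kernel of $H^2(\bar X,\QQ)\to H^2(X,\QQ)$ is spanned by the components of $\Delta$. The abelianization of $\Gamma$ is finite, so ${\rm Pic}(\bar X)\otimes\QQ$ embeds in $H^2(\bar X,\QQ)$. It remains to apply these two remarks to an extension of $L$ to $\bar X$. \hfill$\Box$

\begin{prop}\label{positive}
Suppose that ${\cal A}=\bigotimes K_i^{a_i}$ has a nonzero section $F$ which vanishes at some point of $X$. Then all $a_i$ are positive, and $\bar{\cal A}$ is big.
\end{prop}

{\em Proof.} Suppose that $a_i\leq 0$. For a real number $c$ consider the continuous function $u=\max(\log\|F\|,-c)$. It is integrable on $X$ by (A) and (B). Its lift to $D$ is plurisubharmonic on every slice $D_i\times\{{\rm point}\}$.

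Let $u'(x)$ be the mean of $u$ over the geodesic ball of radius one about $x$ in its slice. In the bounded realization of $D_i$ centred at $x$, the ball and the measure are invariant under multiplication by $e^{i\theta}$. Hence $u'\geq u$. The two functions have the same integral over $X$, so they are equal.

At a zero of $F$ the function $u$ takes its minimum value $-c$. It must then equal $-c$ on the whole ball. This holds for every $c$, so $F$ vanishes on the whole slice. We see that the zero set of $F$ in $D$ is invariant under both $G_i$ and $\Gamma$. It is therefore all of $D$, a contradiction.

The local weights of the metric of $\bar K_i$ are plurisubharmonic off $\Delta$ and have at most $\log\log$ growth, so they extend plurisubharmonically across $\Delta$. Thus every $\bar K_i$ is pseudoeffective. Their sum is big, and so is every combination of them with positive coefficients. \hfill$\Box$

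\section{Restrictions on the base of a fibration}

Let $f:X\dashrightarrow Y$ be a rational fibration, and put $k=\dim Y$. The map $f$ is defined on $\bar X$ outside a subset of codimension two. We denote by
$$L_f\subset\Omega^k_{\bar X}(\log\Delta)$$
the saturation of $f^*K_Y$. It is a line bundle. Pluricanonical forms on $Y$ give sections of its powers, and it is pseudoeffective if $K_Y$ is.

\begin{prop}\label{kappa}
Let $D$ be nonexceptional and let $0<k<n$. Then every invertible subsheaf $L\subset\Omega^k_{\bar X}(\log\Delta)$ has $\kappa(L)\leq 0$. In particular, the base of a rational fibration has $\kappa(Y)\leq 0$.
\end{prop}

{\em Proof.} We may assume that $L$ is saturated. Suppose that $\kappa(L)>0$. For sufficiently divisible $m$, the bundle $L^m$ has two independent sections, and hence a nonzero section that vanishes at a point of $X$. By Proposition \ref{picard}, we may also assume that $L^m|_X$ is an automorphic bundle ${\cal A}$. By Proposition \ref{positive}, $\bar{\cal A}$ is big.

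The inclusion ${\cal A}\to{\rm Sym}^m\Omega^k_X$ is a section of a bundle to which (B) applies. It therefore extends to a map
$$\bar{\cal A}\to{\rm Sym}^m\bigl(\Omega^k_{\bar X}(\log\Delta)\bigr).$$
Outside codimension two, $L^m$ is a subbundle of the target, and it contains the image over $X$. So the map factors through $L^m$. Hence $L$ is big, contrary to Proposition \ref{bogomolov}. \hfill$\Box$

\begin{prop}\label{compact}
If $D$ is nonexceptional and $X$ is compact, then $Y$ is rationally connected.
\end{prop}

{\em Proof.} Suppose it is not. By Proposition \ref{mrc} we may replace $Y$ and assume that $K_Y$ is pseudoeffective. Proposition \ref{picard} gives a metric on $L_f$ with Chern form $\theta=\sum a_i\omega_i$. Pairing the pseudoeffective class $c_1(L_f)$ with $\omega_i^{n_i-1}\prod_{j\neq i}\omega_j^{n_j}$, we get $a_i\geq 0$. So $\theta\geq0$.

View the inclusion of $L_f$ as a holomorphic $k$-form $\eta$ with values in $L_f^{-1}$. Let $T=i^{k^2}\{\eta,\eta\}$, where the bracket combines the wedge product with the Hermitian metric. This is a nonzero semipositive $(k,k)$-form. We show that it is closed by the calculation of Demailly \cite{Demailly}. If $\nabla'$ is the $(1,0)$ part of the Chern connection, then
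$$i\partial\bar\partial T=i^{(k+1)^2}\{\nabla'\eta,\nabla'\eta\}+2\pi\,\theta\wedge T.$$
Multiply by $\omega^{n-k-1}$, where $\omega=\sum\omega_i$, and integrate over $X$. The left side gives zero and both terms on the right are nonnegative. Hence $\nabla'\eta=0$ and $dT=0$.

Let $H\subset X$ be the closure of the preimage of a general very ample divisor of $Y$. Its image has dimension $k-1$, so $T$ restricts to zero on the smooth part of $H$. By Propositions \ref{picard} and \ref{positive}, the class of $H$ contains a K\"ahler form $\omega_H$. We obtain
$$0=\int_HT\wedge\omega^{n-k-1}=\int_X\omega_H\wedge T\wedge\omega^{n-k-1}>0,$$
which is absurd. \hfill$\Box$

\medskip
To finish part (1) of the theorem, we need to treat products of two balls. The argument works for all reducible domains.

\begin{prop}\label{product}
If $D$ is reducible, then $Y$ is not of general type.
\end{prop}

{\em Proof.} Suppose it is. Generically finite covers of $Y$ are of general type as well, so we may assume that the general fibre of $f$ is irreducible. Write $D=D_1\times D'$. The decomposition of forms by bidegree with respect to these two factors extends to $\Omega^k_{\bar X}(\log\Delta)$ by (A). Let $\eta=\sum\eta_j$ be the corresponding decomposition of the inclusion of $L_f$.

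There are algebraically independent functions $\varphi_1,\dots,\varphi_k$ which are ratios of sections of a power of $L_f$. By Proposition \ref{bogomolov}, $d\varphi_l\wedge\eta_j=0$ for all $l$ and $j$. So at a general point every $\eta_j$ is proportional to $d\varphi_1\wedge\dots\wedge d\varphi_k$. The $\eta_j$ have different bidegrees, so only one of them is nonzero. It follows that the tangent space to the fibre is invariant under rescaling the tangent space of $D_1$. In other words, it is the direct sum of its intersections with the tangent spaces of $D_1$ and $D'$.

Choose Zariski open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$ such that $X^\circ\to Y^\circ$ is smooth and is a topological fibre bundle. Let $\Phi$ be a general fibre. The group $\pi_1(X^\circ)$ surjects onto $\Gamma$, so the image $\Lambda$ of $\pi_1(\Phi)$ is normal in $\Gamma$. If $\Lambda$ were trivial, then $\Phi$ would lift to $D$. This is impossible, because bounded holomorphic functions on $\Phi$ are constant. Since $\Gamma$ is torsion free, $\Lambda$ has finite index.

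Let $Z\subset D$ be the closure of a component of the preimage of $\Phi$. It is an irreducible analytic subset invariant under $\Lambda$. The ranks of its projections $p_1$ and $p'$ to the two factors add up to $\dim Z$, so $Z$ is a product near its general point. Hence the analytic set
$$\{(u,v)\in Z\times Z:\ (p_1(u),p'(v))\in Z\}$$
has an interior point, and is therefore all of $Z\times Z$. Thus $Z=p_1(Z)\times p'(Z)$. Both factors are closed and invariant under the dense projections of $\Lambda$. We get $Z=D$, which contradicts $k>0$. \hfill$\Box$

\begin{prop}\label{lie}
If $D$ is a Lie ball and $Y$ is not uniruled, then $k\geq n/2$.
\end{prop}

{\em Proof.} The isotropy representation is the standard representation of ${\rm SO}(n)$ twisted by a character. So the star operator gives an isomorphism $\Omega^k_X\otimes{\cal B}\simeq\Omega_X^{n-k}$, where ${\cal B}$ is a homogeneous line bundle with ${\cal B}^n=K_X^{n-2k}$. By (A), $L_f\otimes\bar{\cal B}$ embeds in $\Omega_{\bar X}^{n-k}(\log\Delta)$. The bundle $L_f$ is pseudoeffective by Proposition \ref{mrc}. If $2k<n$, then $L_f\otimes\bar{\cal B}$ is big, contrary to Proposition \ref{bogomolov}. \hfill$\Box$

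\section{A fourfold of general type}

For $v=(x,y,z)\in\CC^3$ put $q(v)=x^2+y^2+z^2$ and $r(v)=xyz$. All fibres of the map $\psi=(q,r):\CC^3\to\CC^2$ are curves.

\begin{dfn}
Let $C_m\subset(\CC^3)^m$ be the cone $\psi(v_1)=\dots=\psi(v_m)$, and let $Y_m\subset\PP^{3m-1}$ be its projectivization.
\end{dfn}

The scheme $Y_m$ is a complete intersection of $m-1$ quadrics and $m-1$ cubics. It has dimension $m+1$, and its dualizing sheaf is ${\cal O}(m-2)$. Birationally it is a fibre power of the pencil of plane sextics spanned by $q^3$ and $r^2$. The gain of positivity in fibre powers is familiar from \cite{CHM}. Here we need to know that the third power is enough.

\begin{prop}\label{fourfold}
The fourfold $Y_3$ is irreducible and of general type.
\end{prop}

{\em Proof.} At a point $v\neq0$ the map $\psi$ fails to be a submersion only if $(yz,xz,xy)$ is proportional to $(x,y,z)$. This means that either two coordinates vanish or $x^2=y^2=z^2$. In both cases $q\neq 0$, and the restriction of $r$ to the level surface of $q$ has a nondegenerate critical point. The critical values form the curves $r=0$ and $27r^2=q^3$, which are smooth and disjoint where $q\neq0$. So the Morse lemma with a parameter puts $\psi$ in the form $(t,u,u')\mapsto(t,uu')$. The coordinates on the target can be taken to be the same for all critical points in one fibre.

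Consider a point of $C_m$ at which the common value of $\psi$ is not $(0,0)$. The germ of $C_m$ there is either smooth or the product of a smooth germ and the normal toric singularity $u_1u_1'=\dots=u_lu_l'$. In particular, it is rational.

Now consider a nonzero point of $C_m$ over $(0,0)$. One of the $v_i$ is nonzero and has $q(v_i)=0$, so $\psi$ is a submersion at $v_i$. Hence the germ is the product of a germ of $C_{m-1}$ and a smooth curve.

Since $C_1$ is smooth, $Y_2$ has rational singularities. Its dualizing sheaf is ${\cal O}(2+3-6)={\cal O}(-1)$, so $C_2$ has a rational singularity at the vertex too, by Proposition \ref{cone}. The same two local descriptions now show that $Y_3$ has rational singularities. It is normal and connected, and therefore irreducible. It is Gorenstein, so its singularities are canonical. Finally, its canonical sheaf ${\cal O}(2+2+3+3-9)={\cal O}(1)$ is ample. \hfill$\Box$

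\begin{rem}
By adjunction, the exact twist in the dualizing sheaf of $Y_m$ is $5(m-1)-3m=2m-5$. This agrees with $m-2$ only for the fourfold $m=3$, and it is the value $2m-5$ that is used in the proof for both $m=2$ and $m=3$.
\end{rem}

\section{A fibred quotient of the Lie ball}

Let $W$ be the variety of configurations of ten distinct labelled points
$$\alpha_0,\alpha_1,\alpha_2,\quad\beta_0,\beta_1,\beta_2,\quad\gamma_0,\gamma_1,\gamma_2,\quad\zeta$$
on $\PP^1$, up to ${\rm PGL}_2$, such that the binary cubics $A,B,C$ with roots $\alpha,\beta,\gamma$ are linearly dependent. We scale the cubics so that $A+B+C=0$. The points $\alpha,\beta,\zeta$ can be chosen freely, and $C$ then moves in a pencil. A general pencil of cubics has monodromy $S_3$. So $W$ is irreducible of dimension five. We will replace it by a Zariski open subset when convenient.

Let $\ell$ be a linear form vanishing at $\zeta$. For $w\in W$ denote by $S_w$ the minimal resolution of the elliptic surface
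\begin{equation}\label{surface}
y^2=x(x-\ell A)(x+\ell B).
\end{equation}
Its discriminant is a constant multiple of $\ell^6(ABC)^2$. It is a K3 surface with nine fibres of type $I_2$ and one of type $I_0^*$.

Let $M$ be the primitive sublattice of $H^2(S_w,\ZZ)$ spanned rationally by the zero section and the components of the fibres. Its rank is $2+9+4=15$. The monodromy over $W$ fixes $M$ pointwise. Indeed, the singular fibres are labelled, and their components are distinguished by the labelled sections of order at most two that meet them.

The lattice $M^\perp$ has signature $(2,5)$. In this section $D$ is a component of its period domain, which is the Lie ball of dimension five. Let $\Gamma_0$ be the arithmetic group of isometries of the K3 lattice that fix $M$ pointwise and preserve $D$. For the standard theory of K3 surfaces we refer to \cite{Huybrechts}.

\begin{prop}\label{period}
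The period map $W\to\Gamma_0\backslash D$ is birational.
\end{prop}

{\em Proof.} The map is algebraic by Borel's theorem \cite{Borel}. The lattice $M$ contains a class that is ample on all $S_w$, if $W$ is small enough. If $w$ and $w'$ have the same image, then the Torelli theorem gives an isomorphism $S_w\simeq S_{w'}$ which is the identity on $M$. It preserves the elliptic fibration and the labels of the singular fibres, so $w=w'$. Both varieties have dimension five. \hfill$\Box$

\medskip
We can now regard rational functions on $W$ as meromorphic functions on $D$. The next statement is the main step of the construction.

\begin{prop}\label{square}
Let $h$ be a ${\rm PGL}_2$-invariant product of integer powers of the differences $\alpha_i-\beta_j$, $\alpha_i-\gamma_j$, $\beta_i-\gamma_j$. Then $h$ is the square of a meromorphic function on $D$.
\end{prop}

{\em Proof.} The domain $D$ is simply connected, so it suffices to show that $h$ has even order along every component of its divisor. Choose a very general point $p$ of such a component. The K3 surface with period $p$ has Picard number at most $16$. Take a small disc through $p$ with coordinate $\epsilon$, transversal to the component, such that the punctured disc lies over $W$. Let $\pi(\epsilon)\in M^\perp\otimes\CC$ be a nowhere vanishing holomorphic vector that represents it.

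We use the following description of the moduli of elliptic K3 surfaces with a section, see \cite{Miranda} and \cite[Section 2]{ABE}. The Weierstrass equations with coefficients of degrees $8$ and $12$ and with at most rational double points have a geometric quotient by changes of coordinates. The period map identifies it with the arithmetic quotient of the period domain of dimension $18$.

Consequently, after a base change $\epsilon=\tau^e$, our disc lifts to a holomorphic family of such equations, including at $\tau=0$. We enlarge $e$ so that the family has a simultaneous resolution, and so that the roots of the cubic in $x$ and the ten singular fibres depend holomorphically on $\tau$. The family then has the form (\ref{surface}), where the ten points may collide at $\tau=0$. The quartics
$$A'=\ell A,\qquad B'=\ell B,\qquad C'=\ell C$$
are nonzero at $\tau=0$. We choose a coordinate $t$ on $\PP^1$ in which all ten points are finite.

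The form $\Omega_\tau=dx\wedge dt/y$ is nowhere zero on the resolved fibres, including the central one. There are only countably many markings, so for a suitable marking of the family we have
$$[\Omega_\tau]=c(\tau)\,\pi(\tau^e),\qquad c(0)\neq0.$$
This has two consequences. The central fibre has Picard number at most $16$. Also, the order in $\tau$ of every nonzero period of $\Omega_\tau$ is divisible by $e$.

\begin{lem}\label{collision}
Suppose that two points from different triples collide at $t_0$ when $\tau=0$. Then each of $A',B',C'$ has a simple zero at $t_0$ when $\tau=0$, and $\zeta(0)\neq t_0$.
\end{lem}

{\em Proof of the lemma.} All three quartics vanish at $t_0$, because their sum is zero. They cannot all vanish twice, since the equation would not be minimal. This rules out $\zeta(0)=t_0$, and shows that the three orders are $1,1,m$ for some $m\geq1$. The fibre over $t_0$ has type $I^*_{2m-2}$. It absorbs $m+2$ of the nine points $\alpha,\beta,\gamma$ and contributes $2m+2$ to the Picard number.

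At the other singular fibres, either the same thing happens, or $l$ points of a single triple come together. In the second case the fibre has type $I_{2l}$ and contributes $2l-1\geq l$, or it lies over $\zeta$, has type $I_{2l}^*$ and contributes $2l+4\geq l+4$. So the Picard number is at least $2+9+4+m$. Hence $m=1$. \hfill$\Box$

\medskip
Consider such a collision, and call the three colliding roots $\alpha,\beta,\gamma$. By the lemma, $u=x-A'$ and $v=x+B'$ are local coordinates near $(x,t)=(0,t_0)$, and the curve $x=0$ is transversal to both axes when $\tau=0$. Therefore
$$x=\rho(\tau)-g_1u-g_2v,$$
where $g_1$ and $g_2$ are holomorphic units. The point $u=v=0$ has $t=\gamma$, so $\rho=A'(\gamma)=-B'(\gamma)$. Also $B'(\alpha)=-C'(\alpha)$. Hence $\alpha-\beta$, $\alpha-\gamma$ and $\beta-\gamma$ all have the same order in $\tau$ as $\rho$.

In the coordinates $U=g_1u$, $V=g_2v$ we have
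$$\Omega_\tau=\frac{g(U,V,\tau)\,dU\wedge dV}{\sqrt{UV(\rho-U-V)}},\qquad g(0,0,0)\neq0.$$
Take the real triangle $(U,V)=(\rho s_1,\rho s_2)$ with $s_1,s_2\geq0$ and $s_1+s_2\leq1$. Its sides lie on the branch curve, so its preimage in the Weierstrass surface is a $2$-cycle. This cycle lifts to a rational homology class on the resolution. The choice of the lift does not affect the period, because $\Omega_\tau$ vanishes on the exceptional curves. The period equals
$$\pm2\rho^{1/2}\int\frac{g(\rho s_1,\rho s_2,\tau)\,ds_1ds_2}{\sqrt{s_1s_2(1-s_1-s_2)}},$$
and the integral has a finite nonzero limit as $\tau\to0$. So the order of $\rho$ in $\tau$ is divisible by $2e$.

We have shown that the order in $\tau$ of every factor of $h$ is divisible by $2e$. Thus the order of $h$ in $\epsilon$ is even. \hfill$\Box$

\begin{prop}\label{example}
There is a subgroup $\Gamma\subset\Gamma_0$ of finite index and a dominant rational map $\Gamma\backslash D\dashrightarrow Y_3$.
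\end{prop}

{\em Proof.} We use classical invariants of six points on a line. With indices in $\ZZ/3\ZZ$, put
$$P_j(\alpha,\beta)=\prod_i(\alpha_i-\beta_{i+j}).$$
The product $P_0P_1P_2$ is the resultant $R$ of the monic cubics with roots $\alpha$ and $\beta$. If $e_i$ and $e_i'$ are the elementary symmetric functions of the two triples, with $e_0=e_0'=1$, then
$$P_0+P_1+P_2=3e_3e_0'-e_2e_1'+e_1e_2'-3e_0e_3'.$$
The right side is an alternating bilinear form $I$ in the two cubics. A change of basis of the pencil with determinant $d$ multiplies $I$ by $d$ and $R$ by $d^3$. So $J=I^3/R$ depends only on the pencil.

Put $\check\beta_i=\beta_{-i}$ and consider the three triples
$$P^{(1)}=P(\alpha,\beta),\qquad P^{(2)}=P(\alpha,\check\beta),\qquad P^{(3)}=P(\alpha,\gamma).$$
They give the same function $J$ on $W$. The six ratios $P_j^{(\nu)}/P_0^{(\nu)}$ with $j=1,2$ are ${\rm PGL}_2$-invariant. By Proposition \ref{square} they have meromorphic square roots on $D$. The group $\Gamma_0$ acts on these roots by signs. Let $\Gamma$ be the kernel of this action. The roots are then rational functions on $\Gamma\backslash D$, see \cite{BB}.

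We get three vectors $v_\nu$ of rational functions whose squared coordinates are proportional to $P^{(\nu)}$. Each satisfies $q(v_\nu)^3/r(v_\nu)^2=J$. After multiplying $v_\nu$ by $q(v_\nu)/r(v_\nu)$, we have
$$q(v_\nu)=r(v_\nu)=J,\qquad\nu=1,2,3.$$
So $(v_1:v_2:v_3)$ is a rational map to $Y_3$.

It remains to check that the image has dimension four. A general point of the image determines each triple $P^{(\nu)}$ divided by its sum. The first two triples have the same sum, so the nine ratios $P^{(1)}_j/P^{(2)}_{j'}$ are determined. These are the cross-ratios of two of the points $\alpha$ with two of the points $\beta$. If $\alpha=(0,1,\infty)$, they include $\beta_i/\beta_j$ and $(1-\beta_i)/(1-\beta_j)$, which determine $\beta$. This accounts for three dimensions.

Now fix general $\alpha$ and $\beta$, and let $\gamma$ run over the irreducible curve of ordered members of the pencil. The ratio $P_0(\alpha,\gamma)/P_1(\alpha,\gamma)$ is nonzero in general and tends to zero as $\gamma\to\alpha$. It is therefore nonconstant, which gives the fourth dimension. \hfill$\Box$

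\medskip
Together with Proposition \ref{fourfold}, this completes the proof of the Fibration Theorem.

\section{Facts from birational geometry}

The first statement is the logarithmic form of Bogomolov's lemma \cite{Bogomolov}. We recall its proof, since we use the identity in it as well as the conclusion.

\begin{prop}\label{bogomolov}
Let $\Delta$ be a simple normal crossings divisor on a smooth projective variety $V$ of dimension $n$, and let $L$ be a line bundle. Let $\eta$ be a section of $\Omega_V^k(\log\Delta)\otimes L^{-1}$. If $s,s'$ are nonzero sections of $L^m$ with $m>0$, then $d(s'/s)\wedge\eta=0$. In particular, if $\eta\neq0$ and $k<n$, then $L$ is not big.
\end{prop}

{\em Proof.} Pass to a smooth projective generically finite cover on which $s=\sigma^m$, $s'=\sigma'^m$, and the preimage of $\Delta$ has normal crossings. Then $\sigma\eta$ and $\sigma'\eta$ are global logarithmic forms, so they are closed by Deligne's theorem \cite{Deligne}. Hence $d(\sigma'/\sigma)\wedge\eta=0$. If $L$ is big, the differentials $d(s'/s)$ span the cotangent space at a general point. A form of degree less than $n$ whose product with every covector vanishes is zero. \hfill$\Box$

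\begin{prop}\label{mrc}
{\rm (See \cite{GHS}, \cite{BDPP}.)} A smooth projective variety which is not rationally connected has a dominant rational map to a smooth projective variety of positive dimension which is not uniruled. A smooth projective variety which is not uniruled has pseudoeffective canonical class.
\end{prop}

\begin{prop}\label{cone}
{\rm (See \cite{Kollar}.)} Normal toric singularities are rational, and Gorenstein rational singularities are canonical. If a projective complete intersection has rational singularities and ample anticanonical sheaf, then its affine cone has rational singularities.
\end{prop}

\end{document}
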